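\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{microtype}

\title{Parametrized Abel--Jacobi maps\\ and the $L^2$--homology of Torelli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\pH}{{}^{\mathfrak p}\mathcal{H}}
\newcommand{\Ybar}{\overline{Y}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\rank}{rank}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

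\begin{document}
\maketitle

\begin{abstract}
Let $\M_g[\ell]$ be the moduli space of genus $g\geq 2$ curves with a full level $\ell$ structure, the quotient of Torelli space by a congruence subgroup of $\Sp(2g,\Z)$. Its Betti numbers grow at most linearly in $|\Sp(2g,\Z/\ell)|$, and the rates of growth are the $L^2$--Betti numbers of Torelli space.

We prove that the $k$th rate is nonzero if and only if $3g-3\leq k\leq 4g-5$. Thus for $g\geq 3$, and in contrast with both Teichm\"uller space and Siegel space, the $L^2$--homology of Torelli space is not concentrated in the middle degree. In the top degree we find the exact asymptotics:
\[
\dim H^{4g-5}(\M_g[\ell],\Q)\sim
\frac{(5+\sqrt{35})^g+(5-\sqrt{35})^g}{g\cdot 120^g}\;|\Sp(2g,\Z/\ell)|.
\]
Almost all of this top cohomology comes from Siegel modular varieties of genus one and two. In lower degrees we construct classes using parametrized Abel--Jacobi maps.
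\end{abstract}

\section{Introduction}

Let $\Mod_g$ be the mapping class group of a closed oriented surface of genus $g\geq 2$. The \emph{Torelli group} $\I_g$ is the kernel of the surjection $\Mod_g\to\Gamma:=\Sp(2g,\Z)$. The quotient $\T_g$ of Teichm\"uller space by $\I_g$ is \emph{Torelli space}. It is a $K(\I_g,1)$ of complex dimension $3g-3$ on which $\Gamma$ acts properly.

Church and Farb \cite{CF} used parametrized Abel--Jacobi maps to detect homology classes of Torelli groups, and conjectured that in low degrees this homology is stable as a representation of $\Gamma$. Gaifullin \cite{Ga2} recently proved such a stability theorem, and showed that $H_k(\I_g,\Z)$ is finitely generated for $k\leq g-2$. In high degrees the picture is very different: $H_k(\I_g,\Q)$ is infinite-dimensional for $2g-3\leq k\leq 3g-5$ \cite{BBM,Ga1}. This paper concerns the size of the homology of $\T_g$ outside the stable range.

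\para{Measuring the homology of Torelli space}
The usual way to measure an infinite covering space is to pass to finite quotients. For $\ell\geq 3$ let $\Gamma(\ell)$ be the kernel of $\Gamma\to\Sp(2g,\Z/\ell)$. The quotient $\M_g[\ell]:=\T_g/\Gamma(\ell)$ is the moduli space of curves with a full level $\ell$ structure, and is a classifying space for the level $\ell$ subgroup of $\Mod_g$. Define
\[
\beta_k(g):=\lim_{\ell\to\infty}\frac{\dim H^k(\M_g[\ell],\Q)}{|\Sp(2g,\Z/\ell)|}.
\]
By L\"uck's approximation theorem (Theorem~\ref{thm:luck} below) this limit exists, and is the $k$th $L^2$--Betti number of the $\Gamma$--space $\T_g$.

Torelli space is covered by Teichm\"uller space and maps to Siegel space. Each of these has $L^2$--homology only in its middle degree \cite{Mc,Bo}, so one might expect $\beta_k(g)$ to vanish unless $k=3g-3$. Our first main result is that this is true below the middle degree, and fails above it in every degree allowed by Harer's bound $4g-5$ on the cohomological dimension \cite{Ha}.

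\begin{theorem}\label{thm:range}
Let $g\geq 2$. Then $\beta_k(g)\neq 0$ if and only if $3g-3\leq k\leq 4g-5$. Moreover, for $0\leq j\leq g-2$,
\[
\beta_{4g-5-j}(g)\geq \frac{j+1}{24^g\, g!}.
\]
\end{theorem}

\para{The top degree}
At level one the top rational cohomology of moduli space vanishes, by Church--Farb--Putman \cite{CFP} and Morita--Sakasai--Suzuki \cite{MSS}. Fullarton and Putman \cite{FP} discovered that it is large at higher level. For a prime $p$ they proved that
\[
\dim H^{4g-5}(\M_g[p],\Q)\geq \frac{|\Sp(2g,\Z/p)|}{g\,(p^{2g}-1)}.
\]
Our second main result gives the true asymptotics, which exceed this bound by a factor of order $p^{2g}$.

\begin{theorem}\label{thm:top}
For every $g\geq 2$,
\[
\beta_{4g-5}(g)=\frac{(5+\sqrt{35})^g+(5-\sqrt{35})^g}{g\cdot 120^g}.
\]
\end{theorem}

The first three values are $1/240$, $13/51840$ and $71/4147200$. The proof identifies almost all of the top cohomology. It is a sum over the orthogonal splittings of $(\Z/\ell)^{2g}$ into summands of rank $2$ and $4$. A splitting with $m$ summands contributes $(m-1)!$ copies of the tensor product of the middle cohomology groups of the corresponding modular curves and Siegel threefolds. Summands of higher rank make no contribution to leading order.

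The alternating sum of the $\beta_k(g)$ is $\chi(\Mod_g)=\zeta(1-2g)/(2-2g)$ \cite{HZ}. For $g=2$ this is $-1/240$, which gives an independent check of Theorem~\ref{thm:top}. For $g=3$ it is $1/1008$, and we obtain the following.

\begin{corollary}
The nonzero $L^2$--Betti numbers of $\T_3$ are $\beta_6(3)=451/362880$ and $\beta_7(3)=13/51840$.
\end{corollary}

Theorem~\ref{thm:top} can also be read as a statement about a single representation of $\Gamma$. Let $\St_g$ be the Steinberg module, the reduced rational homology of the curve complex. It is a finitely generated $\Mod_g$--module, and by Harer's duality \cite{Ha} the group $H^{4g-5}(\M_g[\ell],\Q)$ is the space of $\Gamma(\ell)$--coinvariants of $H_0(\I_g,\St_g)$. If a module is generated by finitely many vectors with infinite stabilizers, its coinvariants have dimension $o(|\Sp(2g,\Z/\ell)|)$. This gives the next corollary.

\begin{corollary}
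The $\Gamma$--module $H_0(\I_g,\St_g)$ is not spanned by vectors with infinite stabilizers.
\end{corollary}

\para{Remarks}
\begin{enumerate}
\item Our vanishing argument combines the hard Lefschetz theorem with the boundedness of a K\"ahler class. This idea is Gromov's \cite{Gr}, and Eyssidieux \cite{Ey} extended it to variations of Hodge structure. Reinecke \cite{Re} used the fiber dimensions of the period map to prove vanishing theorems in high degrees for the mod $p$ cohomology of $\M_g$ at infinite level.

\item Orthogonal splittings also govern the classes of Fullarton--Putman. The new feature here is that each summand carries modular forms. The Abel--Jacobi classes of \S\ref{sec:AJ} are cohomological relatives of the non-nested abelian cycles of \cite[\S5.2]{CF}.

\item We do not settle the main question left open by \cite{CF} and \cite{Ga2}, namely whether $H_k(\I_g)$ is finitely generated for $g-1\leq k\leq 2g-4$. (See \cite{Ga3} for $g=3$.) The $L^2$--homology does not see this distinction. For $g\geq 4$ we also do not find the exact value of $\beta_k(g)$ when $3g-3\leq k<4g-5$.
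\end{enumerate}

\para{Outline of paper}
In \S\ref{sec:setup} we express the Betti numbers of $\M_g[\ell]$ in terms of curves of compact type, and work out two examples that are used later. In \S\ref{sec:tools} we show that the Hodge class acts almost trivially on cohomology, and deduce three vanishing results. In \S\ref{sec:AJ} we construct classes using Abel--Jacobi maps. In \S\ref{sec:proofs} we prove Theorems~\ref{thm:range} and~\ref{thm:top}.

\section{Setup and first examples}\label{sec:setup}

Cohomology has rational coefficients, except that we extend scalars to $\C$ when using the Hodge filtration $F$. We freely use the existence and strictness of mixed Hodge structures \cite{De}. All genera are fixed, while $\ell\geq 3$ tends to infinity. Put $N_h:=|\Sp(2h,\Z/\ell)|$, with $N_0=1$, and $N:=N_g$. A vector space attached to curves of total genus $h$ is \emph{negligible} if its dimension is $o(N_h)$. A linear map is an \emph{almost isomorphism} if its kernel and cokernel are negligible.

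\para{Families of compact type}
A stable pointed curve has \emph{compact type} if its dual graph is a tree. Let $\M^{\ct}_{h,n}[\ell]$ be the moduli space of such curves $C$, of genus $h$ with $n$ marked points, together with a symplectic isomorphism $H_1(C,\Z/\ell)\approx(\Z/\ell)^{2h}$.

More generally, fix pairs $(g_1,n_1),\ldots,(g_s,n_s)$ with $2g_i-2+n_i>0$ and $\sum g_i=g$. (In statements about families we allow $g=1$.) The corresponding \emph{family} $Y$ is the moduli space of tuples $(C_1,\ldots,C_s)$ of such curves together with a symplectic isomorphism $\bigoplus H_1(C_i,\Z/\ell)\approx(\Z/\ell)^{2g}$. These objects have no automorphisms, so $Y$ is a smooth quasi-projective variety. It is a disjoint union of $N/\prod N_{g_i}$ copies of $\prod\M^{\ct}_{g_i,n_i}[\ell]$. Taking the product of the Jacobians gives a proper \emph{period map}
\[
f\colon Y\to\A_g[\ell]
\]
to the moduli space of principally polarized abelian varieties with level structure.

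Let $\overline M=\prod\overline M_{g_i,n_i}$ be the product of the coarse moduli spaces of stable curves, and let $\Ybar$ be the normalization of $\overline M$ in $Y$. It is projective. Since the boundary has normal crossings, $\Ybar$ is locally a quotient of a polydisc by a finite group. Hence it is a rational homology manifold, and $H^q(\Ybar)$ is pure of weight $q$. The period map extends to a map $\bar f\colon\Ybar\to\A_g^*[\ell]$ to the Satake compactification \cite{Na}, with $\bar f^{-1}(\A_g[\ell])=Y$. Write $\partial Y:=\Ybar\setminus Y$.

\begin{lemma}\label{lem:boundary}
We have $\dim H^*(\Ybar)=O(N)$ and $\dim H^*(\partial Y)=O(N/\ell)$. The maps $H^q_c(Y)\to H^q(\Ybar)\to H^q(Y)$ are almost isomorphisms.
\end{lemma}

\begin{proof}
Triangulate $\overline M$ compatibly with its stratification by topological type and automorphism group. For every $\ell$, the map $\Ybar\to\overline M$ is a covering over each open simplex. Its fiber over a curve $C$ is the set of orbits of the local monodromy group on the $N$ level structures of a nearby smooth curve. If $C$ has a nonseparating node, this group contains a transvection of order $\ell$, so there are at most $N/\ell$ orbits. Thus $\Ybar$ has $O(N)$ cells and $\partial Y$ has $O(N/\ell)$ cells. The first map is therefore an almost isomorphism by the long exact sequence of $(\Ybar,\partial Y)$. The second is Poincar\'e dual to the first in the complementary degree.
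\end{proof}

\para{The boundary spectral sequence}
The complement of $\M_g[\ell]$ in $\M_g^{\ct}[\ell]$ is a normal crossings divisor. Its closed strata are indexed by \emph{marked trees} $T$. A marked tree is a stable tree whose vertices $v$ have genera $g_v$ summing to $g$, together with an orthogonal splitting
\[
(\Z/\ell)^{2g}=\bigoplus_{g_v>0}U_v,\qquad U_v\approx(\Z/\ell)^{2g_v}.
\]
Vertices of genus zero are called \emph{rational}. The stratum of $T$ is $Y_T=\prod_v\M^{\ct}_{g_v,n_v}[\ell]$, where $n_v$ is the valence of $v$ and the level structure on the $v$th factor takes values in $U_v$. The strata with a given underlying tree are among the components of one family.

Let $\det T$ be the top exterior power of the vector space spanned by the edges of $T$. On $\M_g^{\ct}[\ell]$, the extension by zero of the constant sheaf on $\M_g[\ell]$ has the usual resolution
\begin{equation}\label{eq:res}
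\mathcal K^0\to\mathcal K^1\to\cdots,\qquad
\mathcal K^p=\bigoplus_{T\text{ has }p\text{ edges}}\Q_{Y_T}\otimes\det T.
\end{equation}
Here the map from the summand of the contracted tree $T/e$ to that of $T$ is restriction, tensored with $x\mapsto e\wedge x$. Put
\[
E^{p,q}:=\bigoplus_{T\text{ has }p\text{ edges}}H^q(Y_T)\otimes\det T,
\]
with the induced differential $d\colon E^{p,q}\to E^{p+1,q}$.

\begin{lemma}\label{lem:ss}
For every $k$,
\[
\dim H^{6g-6-k}(\M_g[\ell])=\sum_{p+q=k}\dim H^p(E^{\bullet,q},d)+o(N).
\]
\end{lemma}

\begin{proof}
By Poincar\'e duality the left side is $\dim H^k_c(\M_g[\ell])$. The resolution \eqref{eq:res} gives a spectral sequence of mixed Hodge structures converging to this group, whose first page is built from the groups $H^q_c(Y_T)$. By Lemma~\ref{lem:boundary}, this page maps to $(E^{p,q},d)$ by an almost isomorphism of complexes.

The weights of $H_c^q(Y_T)$ are at most $q$. The part of weight less than $q$ dies in the pure group $H^q(\Ybar_T)$, so the sum of these parts is negligible. For $r\geq 2$ the differential $d_r$ maps row $q$ to a row whose weights are less than $q$. By strictness it has rank $o(N)$.
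\end{proof}

\para{First example: the row $q=0$}
Fix a splitting, and let $I$ be its set of summands. A \emph{tree cocycle} on $I$ is a choice of $\epsilon_T\in\det T$, for each tree $T$ with vertex set $I$, such that
\begin{equation}\label{eq:cocycle}
\sum_{e\ni *}e\wedge\epsilon_{T'/e}=0
\end{equation}
for every tree $T'$ with vertex set $I\sqcup\{*\}$ in which $*$ has valence at least $3$. These equations are the components of $d\epsilon=0$ on the strata with the same splitting and one rational vertex. Let $K(I)$ be the space of tree cocycles. For example, when $|I|=3$ there are three trees and one equation.

\begin{lemma}\label{lem:arnold}
If $|I|=m$ then $\dim K(I)=(m-1)!$. For every tree $T$ on $I$ there is a tree cocycle with $\epsilon_T\neq 0$.
\end{lemma}

\begin{proof}
Take the exterior algebra on symbols $\omega_{ab}=\omega_{ba}$, for $a\neq b$ in $I$. A tree determines a monomial of degree $m-1$, up to sign. If $*$ has neighbors $a_0,\ldots,a_k$, then \eqref{eq:cocycle} says that $\epsilon$, viewed as a functional on the span of the tree monomials, kills
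\begin{equation}\label{eq:arnold}
\sum_{i=0}^k(-1)^i\bigwedge_{j\neq i}\omega_{a_ia_j}
\end{equation}
times the product of the remaining edges.

Now send $\omega_{ab}$ to the form $d\log(z_a-z_b)$ on $\C^I$. Arnold \cite{Ar} proved that the relations \eqref{eq:arnold} with $k=2$ present the algebra generated by these forms, and that its degree $m-1$ part has dimension $(m-1)!$. A monomial of degree $m-1$ gives a nonzero form exactly when it is a tree, and each relation involves either only trees or no trees. The relations with $k>2$ also hold among the forms. Indeed \eqref{eq:arnold} is the sum of the residues of $\bigwedge_j d\log(w-z_{a_j})$ at the points $w=z_{a_i}$, and the residue at $w=\infty$ is zero. So $K(I)$ is dual to the degree $m-1$ part of Arnold's algebra, and both claims follow.
\end{proof}

\para{Second example: elliptic curves}
Let $\mathcal E^j$ be the $j$--fold fiber power of the universal elliptic curve over $\A_1[\ell]$. A cusp form $\phi$ of weight $j+2$ and full level $\ell$ defines a holomorphic form
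\[
\phi(\tau)\,d\tau\wedge dz_1\wedge\cdots\wedge dz_j
\]
on $\mathcal E^j$, which extends to any smooth compactification \cite{Sh}. Let $S_{j+2}$ be the space of these forms. By the classical dimension formula,
\begin{equation}\label{eq:cusp}
\dim S_{j+2}=\frac{j+1}{24}N_1+o(N_1).
\end{equation}

\section{Tools for computing $\beta_k$}\label{sec:tools}

Let $\lambda\in H^2(\A_g^*[\ell])$ be the Hodge class, which is ample. We use the same letter for its pullbacks.

\para{The Hodge class is almost zero}
We need the following form of L\"uck's theorem \cite{Lu}. It is often stated for nested subgroups; for the general case see \cite{ES}.

\begin{theorem}[Approximation]\label{thm:luck}
Let $G_i$ be finite index normal subgroups of a group $G$, such that each nontrivial element of $G$ lies in only finitely many $G_i$. Let $C$ be a complex of finitely generated free $\Q G$--modules. Then in each degree the Betti number of $C\otimes_{G}\Q[G/G_i]$, divided by $[G:G_i]$, converges to the $L^2$--Betti number of $C$.
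\end{theorem}

The limit defining $\beta_k(g)$ is the case where $G=\Gamma$ and $C$ consists of the $\I_g$--coinvariants of a finite type free resolution of $\Q$ over $\Mod_g$.

\begin{proposition}\label{prop:lambda}
For every family $Y$, cup product with $\lambda$ has rank $o(N)$ on $H^*(\Ybar)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:boundary} it suffices to prove this for $H^*(Y)$. Cohomology at level $\ell$ injects into cohomology at level $3\ell$, and this change multiplies $N$ by a bounded factor. So we may assume that $3$ divides $\ell$.

Let $G=\Gamma(3)$. Choose a finite simplicial complex $K$ with ordered vertices that is homotopy equivalent to the family at level $3$. The period map determines a $G$--cover $\widetilde K\to K$, and $Y\simeq\widetilde K/\Gamma(\ell)$. A nonzero multiple of $\lambda$ is represented on $G$ by a bounded homogeneous integral cocycle $\sigma$, namely Meyer's signature cocycle \cite{Me}. Choose an equivariant map $\psi$ from the vertices of $\widetilde K$ to $G$, and set
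\[
c(v_0,v_1,v_2)=\sigma(\psi v_0,\psi v_1,\psi v_2),\qquad
b(v_0,v_1)=\sigma(1,\psi v_0,\psi v_1).
\]
Then $c$ is an invariant cocycle representing this multiple of $\lambda$. The cochain $b$ is bounded, and $\delta b=c$. For any square-summable cocycle $\alpha$ we have $c\cup\alpha=\delta(b\cup\alpha)$, and $b\cup\alpha$ is square-summable. So $c$ acts as zero on the $L^2$--cohomology of $\widetilde K$.

Cup product with $c$ is a cochain map given by matrices over $\Z G$. Let $D$ be its mapping cone. By the previous paragraph and the additivity of von Neumann dimension, the total $L^2$--Betti number of $D$ is twice that of $\widetilde K$. At level $\ell$, the total Betti number of the cone is
\[
2\dim H^*(Y)-2\rank\bigl(\lambda\colon H^*(Y)\to H^*(Y)\bigr).
\]
Applying Theorem~\ref{thm:luck} to $D$ and to $\widetilde K$ shows that this rank is $o(N)$.
\end{proof}

\para{Perverse sheaves are almost concentrated}
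Write $\pH^i$ for perverse cohomology. We use two standard facts \cite{BBD,dCM}.
\begin{enumerate}
\item[(P1)] Suppose that a map $h$ has image of dimension at most $a$ and fibers of dimension at most $e$. Then $\pH^i(Rh_!\Q)=0$ for $i>a+2e$.
\item[(P2)] Let $h\colon X\to B$ be a map of projective varieties, with $X$ a rational homology manifold. Then $Rh_*\Q\approx\bigoplus_iP^i[-i]$, where each $P^i=\pH^i(Rh_*\Q)$ is semisimple. If $L$ is an ample class on $B$, then $L^k\colon H^{-k}(B,P^i)\to H^k(B,P^i)$ is an isomorphism for all $k\geq 0$.
\end{enumerate}

\begin{proposition}\label{prop:conc}
Let $Y$ be a family, and for each $\ell$ let $P$ be a subquotient of $\pH^i(Rf_*\Q_Y)$. Then $H^k_c(\A_g[\ell],P)$ is negligible for all $k\neq 0$.
\end{proposition}

\begin{proof}
Apply (P2) to $\bar f$. The groups $H^*(\A_g^*[\ell],P^i)$ are summands of $H^*(\Ybar)$, and they are preserved by $\lambda$ because $\lambda$ comes from the base. For $k>0$, the class $\lambda$ is injective on $H^{-k}(\A_g^*[\ell],P^i)$. This group is therefore negligible by Proposition~\ref{prop:lambda}, and so is the isomorphic group in degree $k$.

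By proper base change, the cohomology of $P^i$ on $\A_g^*[\ell]\setminus\A_g[\ell]$ is a summand of $H^*(\partial Y)$, which is negligible. Hence $H^k_c(\A_g[\ell],P^i)$ is negligible for $k\neq 0$. Finally, $P$ is a direct summand of the restriction of $P^i$, by semisimplicity.
\end{proof}

We next use this to find the lowest degree in which a factor of $Y_T$ has substantial cohomology.

\begin{proposition}\label{prop:low}
Let $h\geq 1$ and $Y=\M^{\ct}_{h,n}[\ell]$.
\begin{enumerate}
\item[(a)] The group $H^q(Y)$ is negligible for $q<2h-1$. If $h\geq 3$, it is also negligible for $q=2h-1$.
\item[(b)] If $h\leq 2$, then $f^*\colon H^{2h-1}(\A_h[\ell])\to H^{2h-1}(Y)$ is an almost isomorphism. The dimension of its source is asymptotic to $N_1/12$ for $h=1$, and to $N_2/1440$ for $h=2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $a(1)=1$, and $a(h)=3h-3$ for $h\geq 2$. Then $a(h)\geq 2h-1$, with equality only for $h\leq 2$.

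Let $Z\subset Y$ be the locus of curves with a given dual tree, having $p$ edges and $m$ vertices of positive genera $h_1,\ldots,h_m$. A principally polarized abelian variety determines its indecomposable factors. So by the Torelli theorem, $f(Z)$ has dimension $a_Z=\sum a(h_i)$, and the fibers of $f|_Z$ have dimension $\dim Z-a_Z$. Since $Z$ has codimension $p$, fact (P1) shows that $Rf_!\Q_Z$ lies in perverse degrees at most $2\dim Y-(2p+a_Z)$. As $p\geq m-1$, we have
\[
2p+a_Z\geq 2p+2h-m\geq 2h-1+p.
\]
If $h\geq 3$, then $2p+a_Z\geq 2h$ for every $Z$, including the one with $p=0$.

It follows that $Rf_*\Q_Y$ lies in perverse degrees at most $2\dim Y-(2h-1)$, and at most $2\dim Y-2h$ if $h\geq 3$. By Proposition~\ref{prop:conc}, the compactly supported cohomology of $Y$ is negligible above these degrees. Poincar\'e duality gives (a).

Now let $h\leq 2$, and put $a=2h-1=\dim\A_h[\ell]$. The map $f$ is surjective, all of its fibers have the same dimension $e$, and its general fiber is irreducible. Consider the top perverse cohomology sheaf $P=\pH^{a+2e}(Rf_*\Q)$. A simple summand of $P$ with support of dimension $s$ contributes to $R^{a+2e-s}f_*\Q$, which forces $s=a$. On a dense open set $R^{2e}f_*\Q$ is constant of rank one. Hence $P=\Q[a]$.

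Proposition~\ref{prop:conc} now gives two conclusions. First, the cohomology of $\A_h[\ell]$ is negligible outside degree $a$. Second,
\[
\dim H^a(Y)=\dim H_c^{a+2e}(Y)=\dim H^a(\A_h[\ell])+o(N_h).
\]
Pullback along a projective surjection of smooth varieties is injective, so $f^*$ is an almost isomorphism. The first conclusion shows that $\dim H^a(\A_h[\ell])$ is asymptotic to $|\chi(\A_h[\ell])|=N_h\,|\chi(\Sp(2h,\Z))|$. By \cite{Hd}, we have $\chi(\Sp(2,\Z))=\zeta(-1)=-1/12$ and $\chi(\Sp(4,\Z))=\zeta(-1)\zeta(-3)=-1/1440$.
\end{proof}

\para{Holomorphic forms}
Our last tool will show that the classes of \S\ref{sec:AJ} are not coboundaries.

\begin{proposition}\label{prop:hol}
Let $Y$ be a family with a factor of genus $2$. Let $Z$ be the disjoint union of the boundary divisors of $Y$ on which this factor has two components of genus $1$. Then the restriction map $F^qH^q(Y)\to H^q(Z)$ has rank $o(N)$.
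\end{proposition}

\begin{proof}
By Lemma~\ref{lem:boundary} we may replace the source by $H^{q,0}(\Ybar)$. By Proposition~\ref{prop:lambda}, it then suffices to show that a class $\alpha\in H^{q,0}(\Ybar)$ with $\lambda\cup\alpha=0$ restricts to zero on $Z$.

Let $\widehat Y\to\Ybar$ be a resolution that is an isomorphism over $Y$, and regard $\alpha$ as a holomorphic $q$--form on $\widehat Y$. We may assume that $q<n:=\dim Y$. Let $\kappa$ be a K\"ahler form on $\widehat Y$. Let $\theta$ be the pullback of the Fubini--Study form under an embedding of $\A_g^*[\ell]$ by a multiple of $\lambda$. Then
\[
\int_{\widehat Y} i^{q^2}\alpha\wedge\bar\alpha\wedge\theta\wedge\kappa^{n-q-1}=0.
\]
At a point of $Y$ we can write $\theta=i\sum f^*\eta_j\wedge f^*\bar\eta_j$, where the $\eta_j$ form a basis of the cotangent space of $\A_g[\ell]$. The integrand is then a positive multiple of $\sum|\alpha\wedge f^*\eta_j|^2$. Therefore $\alpha\wedge f^*\eta=0$ for every local holomorphic $1$--form $\eta$ on $\A_g[\ell]$.

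Near a general point of $Z$, let $t$ be a local equation for $Z$. The off-diagonal period of the genus $2$ factor vanishes on $Z$, but does not vanish identically. So it has the form $t^ru$, with $r\geq 1$ and $u$ a unit. Taking $\eta$ to be its differential gives
\[
\alpha\wedge(ru\,dt+t\,du)=0.
\]
Setting $t=0$, we find that $\alpha\wedge dt$ vanishes along $Z$. This says that $\alpha$ restricts to the zero form on $Z$.
\end{proof}

\section{The Abel--Jacobi map and the boundary}\label{sec:AJ}

In this section we multiply tree cocycles by forms pulled back along an Abel--Jacobi map. Each additional Abel--Jacobi coordinate raises the degree by one.

Fix $0\leq j\leq g-2$, and fix a splitting of $(\Z/\ell)^{2g}$ into a set $I$ of $g$ summands of rank $2$. Choose distinct elements $c,v_0,\ldots,v_j$ of $I$. Let $T$ be any marked tree with this splitting, possibly with rational vertices. A curve $C\in Y_T$ has one elliptic component $E_v$ for each $v\in I$, and all its other components are rational. Thus $\Jac(C)=\prod_v\Jac(E_v)$.

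Choose smooth points $x_i$ of $C$ on $E_{v_i}$. Let $z_i\in\Jac(E_c)$ be the $c$--component of the image of $x_i-x_0$ under the Abel--Jacobi map. Concretely, $C$ retracts onto $E_c$, each $E_{v_i}$ is sent to a point, and $z_i$ is the difference of two of these points. In particular $z_i$ does not depend on the choices. We obtain a \emph{parametrized Abel--Jacobi map}
\[
J_T\colon Y_T\to B:=\mathcal E^j\times\A_1[\ell]^{g-1},\qquad
C\mapsto\bigl((E_c;z_1,\ldots,z_j),(E_v)_{v\neq c}\bigr).
\]
Since $J_T(C)$ depends only on $C$, these morphisms are compatible with the inclusions of strata.

\begin{theorem}\label{thm:AJ}
For $0\leq j\leq g-2$,
\[
\dim H^{g-1}(E^{\bullet,g+j},d)\geq\frac{j+1}{24^g\,g!}\,N+o(N).
\]
\end{theorem}

\begin{proof}
Put $q=g+j$. With $I$ as above, let $T_0$ be the star on $I$ with center $c$. By Lemma~\ref{lem:arnold} we can choose $\epsilon\in K(I)$ with $\epsilon_{T_0}\neq 0$. Each $\alpha\in S_{j+2}\otimes S_2^{\otimes(g-1)}$ is a holomorphic $q$--form on $B$ that extends to a smooth compactification. Define
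\[
\xi(\alpha):=\sum_T\,[J_T^*\alpha]\otimes\epsilon_T\ \in\ F^qE^{g-1,q},
\]
where $T$ runs over the trees with vertex set $I$.

\para{Step 1: $\xi(\alpha)$ is a cocycle}
All vertices of these trees have genus $1$, so the only way to add an edge is to create a rational vertex $*$. The component of $d\xi(\alpha)$ on such a tree $T'$ is
\[
[J_{T'}^*\alpha]\otimes\sum_{e\ni *}e\wedge\epsilon_{T'/e},
\]
by the compatibility of the maps $J_T$. This vanishes by \eqref{eq:cocycle}.

\para{Step 2: $\xi$ is injective}
On $Y_{T_0}$ the points at which the other components meet $E_c$ vary freely, so $J_{T_0}$ is dominant. If $\alpha\neq 0$, then $J_{T_0}^*\alpha$ is a nonzero form that extends holomorphically to a smooth compactification of $Y_{T_0}$. Such a form has nonzero class in $H^q(Y_{T_0})$ \cite{De}.

\medskip
Carry out this construction for each of the $N/(g!\,N_1^g)$ unordered splittings into summands of rank $2$. Let $V$ be the direct sum of the resulting spaces of cocycles. By \eqref{eq:cusp},
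\[
\dim V=\frac{j+1}{24^g\,g!}\,N+o(N).
\]

\para{Step 3: almost none of $V$ consists of coboundaries}
Since $V\subset F^qE^{g-1,q}$, strictness shows that any coboundary in $V$ lies in $d(F^qE^{g-2,q})$. Let $\pi$ be the projection of $E^{g-1,q}$ onto the summands whose trees have $g$ vertices of genus $1$. Then $\pi$ is the identity on $V$. Contracting an edge of such a tree produces a vertex of genus $2$. So $\pi\circ d$ is a sum of restriction maps of the kind considered in Proposition~\ref{prop:hol}, and has rank $o(N)$ on $F^qE^{g-2,q}$. The coboundaries in $V$ therefore form a negligible subspace.
\end{proof}

\section{The growth of the cohomology of $\M_g[\ell]$}\label{sec:proofs}

We now assemble these results to prove the two main theorems.

\subsection{Proof of Theorem~\ref{thm:top}}\label{sec:topproof}

By Lemma~\ref{lem:ss}, we must compute the cohomology of $(E^{p,q},d)$ in total degree $2g-1$.

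Consider a tree with $m$ vertices of positive genus and $r$ rational vertices, so that $p=m+r-1$. It has at most $N/\prod N_{g_v}$ markings. By Lemma~\ref{lem:boundary}, the $v$th factor of $Y_T$ has total Betti number $O(N_{g_v})$. So by the K\"unneth formula and Proposition~\ref{prop:low}(a), the contribution of this tree to $E^{p,q}$ is negligible unless
\[
q\geq\sum_{g_v>0}(2g_v-1)=2g-m,
\]
that is, unless $p+q\geq 2g-1+r$. In particular,
\begin{equation}\label{eq:below}
E^{p,q}\text{ is negligible whenever }p+q<2g-1.
\end{equation}
In total degree $2g-1$, only trees with $r=0$ and with all $g_v\leq 2$ can contribute.

For a splitting $I$ into summands of ranks $2$ and $4$, put
\[
W(I):=\bigotimes_{v\in I}H^{2g_v-1}(\A_{g_v}[\ell]).
\]
By Proposition~\ref{prop:low}(b), pullback along the period maps gives an almost isomorphism
\begin{equation}\label{eq:degree}
\bigoplus_I\ \bigoplus_{T\text{ a tree on }I}W(I)\otimes\det T\ \longrightarrow\bigoplus_{p+q=2g-1}E^{p,q}.
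\end{equation}

We compute $d$ on the source of \eqref{eq:degree}. There are two ways to add an edge to $T$. The first is to split a vertex of genus $2$ into two vertices of genus $1$. On the resulting stratum, the period map of that vertex factors through $\A_1[\ell]\times\A_1[\ell]$, which has no cohomology in degree $3$. So these components of $d$ vanish. The second is to create a rational vertex. This does not change the splitting, and $W(I)$ injects into the cohomology of the resulting stratum. So these components of $d$ are the equations \eqref{eq:cocycle}, tensored with $W(I)$.

The kernel of $d$ on the source of \eqref{eq:degree} is therefore
\[
\bigoplus_I K(I)\otimes W(I).
\]
By \eqref{eq:below} the coboundaries in this degree are negligible. So this space has the same dimension as $H^{4g-5}(\M_g[\ell])$, up to $o(N)$.

There are $N/(a!\,b!\,N_1^aN_2^b)$ splittings with $a$ summands of rank $2$ and $b$ summands of rank $4$. Lemma~\ref{lem:arnold} and Proposition~\ref{prop:low}(b) now give
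\[
\beta_{4g-5}(g)=\sum_{a+2b=g}\frac{(a+b-1)!}{a!\,b!}\left(\frac1{12}\right)^a\left(\frac1{1440}\right)^b.
\]
This is the coefficient of $t^g$ in $-\log(1-t/12-t^2/1440)$. Since
\[
1-\frac{t}{12}-\frac{t^2}{1440}=\left(1-\frac{5+\sqrt{35}}{120}\,t\right)\left(1-\frac{5-\sqrt{35}}{120}\,t\right),
\]
the theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:range}}

\para{Degrees $3g-3\leq k\leq 4g-5$}
Write $k=4g-5-j$ with $0\leq j\leq g-2$. Then $6g-6-k=(g-1)+(g+j)$. The lower bound for $\beta_k(g)$ follows from Lemma~\ref{lem:ss} and Theorem~\ref{thm:AJ}.

\para{Degrees $k>4g-5$}
Here $\beta_k(g)=0$ by Lemma~\ref{lem:ss} and \eqref{eq:below}. This also follows from \cite{Ha}.

\para{Degrees $k<3g-3$}
Let $h\colon\M_g[\ell]\to\A_g[\ell]$ be the period map, and put $P^i=\pH^i(Rh_!\Q)$. The Torelli theorem says that $h$ has finite fibers, so (P1) gives $P^i=0$ for $i>3g-3$.

Pushing forward the resolution \eqref{eq:res} gives a spectral sequence of perverse sheaves
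\[
\pH^{i}(Rf_*\mathcal K^p)\ \Longrightarrow\ P^{i+p}.
\]
Hence each $P^i$ has a filtration, of length bounded independently of $\ell$, whose quotients are subquotients of perverse cohomology sheaves of the complexes $Rf_*\Q_Y$. Here $Y$ runs over a fixed finite list of families. By Proposition~\ref{prop:conc}, the group $H^s_c(\A_g[\ell],P^i)$ is negligible for $s\neq 0$.

These groups form the second page of a spectral sequence converging to $H^{s+i}_c(\M_g[\ell])$. So $H^n_c(\M_g[\ell])$ is negligible for $n>3g-3$. By Poincar\'e duality $H^k(\M_g[\ell])$ is negligible for $k<3g-3$, which completes the proof. \qed

\end{document}
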